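\documentclass[12pt]{amsart}

\title[Counting hyperbolic manifolds and torsion: the growth rate]{The growth rate of the number of hyperbolic manifolds of bounded diameter and of their homological torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thmnew}{Theorem}
\newtheorem{cornew}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{innerthmrep}{Theorem}
\newenvironment{thmrep}[1]
  {\renewcommand\theinnerthmrep{#1}\innerthmrep}
  {\endinnerthmrep}
\theoremstyle{definition}
\newtheorem{dff}[thm]{Definition}

\newcommand{\card}[1]{\left|#1\right|}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
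\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\begin{abstract}
We show that for every $n\geq 3$, the closed hyperbolic $n$-manifolds of diameter at most $d$ fall into $\exp\exp((n-1)d+O(\log d))$ commensurability classes. The same expression gives the largest order of the torsion subgroup of $H_i$ of such a manifold, for every $1\leq i\leq n-2$.

Both lower bounds come from a construction of closed hyperbolic $n$-manifolds of arbitrarily large volume $v$ and diameter at most $(\log v+\log\log v)/(n-1)+O(1)$, which is asymptotically as small as possible.
\end{abstract}

\maketitle

\section{Introduction}

A closed hyperbolic $n$-manifold $M$ is the image of a ball of radius $\diam(M)$ in $\HH^n$, so that
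\begin{equation}\label{eq_vol}
\vol(M)\leq C\cdot e^{(n-1)\diam(M)},
\end{equation}
where $C$ depends only on $n$. In this note we show that this elementary inequality predicts the correct growth rate of two quantities: the number of manifolds of bounded diameter and the amount of torsion in their homology. Closed hyperbolic manifolds are assumed to be connected and orientable.

\subsection{New results}
Let $N^{\diam}_n(d)$ be the number of isometry classes of closed hyperbolic $n$-manifolds of diameter at most $d$, and let $NC^{\diam}_n(d)$ be the number of commensurability classes they represent. Petri \cite[Theorem 1]{Pet} proved that for $n\geq 3$ and large $d$, the quantity $\log\log NC^{\diam}_n(d)$ lies between $ad$ and $bd$ for some constants $0<a<b$. We determine its asymptotic behavior.

\begin{thmnew}\label{thm_count} For every $n\geq 3$ there is a $C>0$ such that, for all large $d$,
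\[(n-1)d-C\log d\leq \log\log NC^{\diam}_n(d)\leq\log\log N^{\diam}_n(d)\leq (n-1)d+\log d+C.\]
\end{thmnew}

Following \cite{Pet}, let $\PP_{n,d}$ be the uniform probability measure on these commensurability classes. It turns out that a random class nearly saturates \eqref{eq_vol}.

\begin{cornew}\label{cor_vol} For every $n\geq 3$ there is a $C>0$ such that
\[\lim_{d\to\infty}\PP_{n,d}\left[\begin{array}{c}\text{every manifold of diameter $\leq d$ in the class}\\ \text{has volume at least } d^{-C}e^{(n-1)d}\end{array}\right]=1.\]
\end{cornew}

Next, let $T_{n,i}(d)$ be the maximum of $\card{H_i(M,\ZZ)_{\tors}}$ over all closed hyperbolic $n$-manifolds $M$ of diameter at most $d$. Only the degrees $1\leq i\leq n-2$ can carry torsion. Petri \cite[Theorem 2]{Pet} proved that $\log\log T_{n,i}(d)\leq Cd$, and observed that for $n=3$ a conjecture of Bergeron and Venkatesh \cite{BerVen} would give a linear lower bound. We find the growth rate unconditionally, in all dimensions and degrees.

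\begin{thmnew}\label{thm_torsion} For every $n\geq 3$ there is a $C>0$ such that, for $1\leq i\leq n-2$ and all large $d$,
\[(n-1)d-C\log d\leq \log\log T_{n,i}(d)\leq (n-1)d+C.\]
\end{thmnew}

We do not know the true size of the second order term in either theorem.

The lower bounds require manifolds for which \eqref{eq_vol} is almost an equality, and constructing these is the main step.

\begin{thmnew}\label{thm_cover} Let $n\geq 2$ and let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type. There are $c,C>0$ such that for all large $d$, the manifold $M$ has a finite cover $M'$ with
\[\diam(M')\leq d\quad\text{and}\quad \vol(M')\geq c\cdot e^{(n-1)d}/d.\]
In particular, $(n-1)\diam(M')\leq \log\vol(M')+\log\log\vol(M')+C$.
\end{thmnew}

The covers are obtained by cutting a congruence cover along the preimage of a totally geodesic hypersurface, taking many copies of the result and regluing them at random. Such covers factor through a free quotient of the fundamental group, and the difficulty is that passing to a quotient might destroy much of the volume growth. The point is that a typical geodesic of length $d$ meets the hypersurface at least once in every $O(\log d)$ units of time. As a result, a congruence cover whose degree is only polynomial in $d$ keeps a definite proportion of these geodesics apart in the free quotient.

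\subsection{Counting manifolds}
For $n\geq 4$, Burger, Gelander, Lubotzky and Mozes \cite{BGLM} showed that the logarithm of the number of hyperbolic $n$-manifolds of volume at most $v$ is of order $v\log v$. Gelander and Levit \cite{GelLev} obtained the same for commensurability classes. Counting by diameter goes back to Young \cite{You}, who proved that $\log\log N^{\diam}_n(d)$ is of order $d$. The lower bounds in \cite{You,Pet} use a fixed manifold or fixed building blocks, and the constant $a$ depends on their geometry.

\subsection{Volume and torsion}
For $n\geq 4$, Bader, Gelander and Sauer \cite{BGS} proved that
\begin{equation}\label{eq_bgs}
\log\card{H_i(M,\ZZ)_{\tors}}\leq C\cdot\vol(M).
\end{equation}
Alexandrov \cite{Ale} recently showed that this is sharp, by constructing closed arithmetic manifolds of every dimension $n\geq 3$ whose torsion is exponential in their volume.

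Note that for $n\geq 4$, the upper bounds in Theorems \ref{thm_count} and \ref{thm_torsion} are not new: they follow from \eqref{eq_vol} and \cite{BGLM,BGS}. In dimension $3$ both of these volume bounds fail. There, Young and Petri cover the manifold by balls of the size of its injectivity radius, which leads to a larger exponent. We obtain the exponent $2$ by treating Margulis tubes separately.

\subsection{Small diameters}
As far as we know, asymptotically optimal diameters had only been achieved for surfaces. Budzinski, Curien and Petri \cite{BCP} proved that the minimal diameter in genus $g$ is $(1+o(1))\log g$. Mathien and Petri \cite{MatPet} improved the upper bound to $\log g+25\log\log g+O(1)$, and Cai and Luo \cite{CaiLuo} found covers of diameter $(1+o(1))\log g$ of any closed hyperbolic surface. All three constructions rely on pants decompositions. For $n=2$, Theorem \ref{thm_cover} replaces the constant $25$ by $1$, although only along a sequence of genera.

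We borrow several ideas from this line of work. Our exploration argument is modeled on those of Bollob\'as and Fernandez de la Vega \cite{BolFer} and of \cite{BCP}. Letting the building block grow with the manifold is the strategy of \cite{MatPet}. Random lifts \cite{AmiLin} of the graph dual to a decomposition of a well chosen cover are used in \cite{CaiLuo}.

\section{Background material}

We write $h=n-1$. The letters $c$ and $C$ stand for positive constants that may change from line to line. They may depend on the dimension and on the base pair defined below, but not on the parameters $q$, $R$ and $d$. Half-spaces are closed subsets of $\HH^n$, and $\overline{\HH}{}^n$ is the union of $\HH^n$ and its sphere at infinity. Homology has integer coefficients.

\subsection{Arithmetic manifolds}
Let $k\subset\RR$ be a totally real number field with ring of integers $\OO$. Let
\[f=-c_0x_0^2+c_1x_1^2+\dots+c_nx_n^2,\qquad c_j\in\OO,\quad c_j>0,\]
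be a form that is anisotropic over $k$ and whose non-trivial Galois conjugates are definite. We identify $\HH^n$ with a sheet of $\{f=-1\}$ and denote the standard basis by $\mathbf e_0,\dots,\mathbf e_n$. The elements of $\SO(f,\OO)$ that preserve this sheet and are congruent to the identity modulo $3$ form a torsion-free uniform lattice $\Gamma^f$. A closed hyperbolic manifold is \emph{arithmetic of simplest type} if it is commensurable with some $\Gamma^f\backslash\HH^n$.

\begin{dff} A \emph{base pair} $(\Gamma,w)$ consists of a finite index subgroup $\Gamma<\Gamma^f$ and a vector $w\in\Gamma^f\cdot\mathbf e_n$. We then write $M=\Gamma\backslash\HH^n$ and $P=w^\perp\cap\HH^n$, and let $\Pi$ be the stabilizer of $w$ in $\Gamma$.
\end{dff}

The closed hypersurface $\Sigma=\Pi\backslash P$ is embedded and two-sided in $M$, as in \cite{Mil}. Indeed, the reflection $r$ in $P$ normalizes $\Gamma^f$. If $\gamma\in\Gamma$ and $\gamma P$ meets $P$, then $r\gamma r\gamma^{-1}\in\Gamma^f$ has a fixed point and is therefore trivial. So $\gamma w=\pm w$, and reduction modulo $3$ gives $\gamma w=w$.

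Fix a point $o\in\HH^n\setminus\Gamma P$ and put $|\gamma|=\dist(o,\gamma o)$. For a prime number $q$, let $\Gamma_q\lhd\Gamma$ be the kernel of reduction modulo $q$, and set
\[M_q=\Gamma_q\backslash\HH^n,\qquad m=[\Gamma:\Gamma_q]\leq q^C.\]

\begin{thm}\label{thm_gap} The first non-zero Laplace eigenvalue of $M_q$ is bounded below by a positive constant independent of the prime $q$.
\end{thm}

This follows from a theorem of Salehi Golsefidy and Varj\'u \cite{SalVar}: if the Zariski closure of a finitely generated subgroup of $\GL_l(\ZZ)$ has perfect identity component, then the Cayley graphs of its reductions modulo primes are expanders. It applies to $\Gamma$ by restriction of scalars and Borel density. Expansion of the Cayley graphs is equivalent to a uniform spectral gap for the covers by Brooks \cite{Bro}.

We need the following standard consequence (compare \cite{GorNev}). Here $B_R$ is a ball of radius $R$ in $\HH^n$.

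\begin{lem}\label{lem_cosets} There is an $\eta>0$ such that for all primes $q$, all $g\in\Gamma$ and all $R\geq 1$,
\[\left|\#\{\gamma\in\Gamma_qg:\ |\gamma|\leq R\}-\frac{\vol(B_R)}{m\vol(M)}\right|\leq Ce^{(h-\eta)R}.\]
In particular, $\diam(M_q)\leq C\log q$.
\end{lem}

\begin{proof} Choose $0<s<h/2$ such that $s(h-s)$ is less than the constant in Theorem \ref{thm_gap}. The spherical functions of the non-zero eigenvalues of $M_q$ are then bounded by $Ce^{-st}$ at radius $t$. So the operator $I_R$ that integrates the lift of a function over balls of radius $R$ has norm at most $Ce^{(h-s)R}$ on the functions of mean zero in $L^2(M_q)$. Let $\phi$ and $\psi$ be the uniform probability densities on the balls of a small radius $\theta$ around the images of $o$ and $go$. Then
\[\langle I_R\phi,\psi\rangle=\vol(B_R)/\vol(M_q)+O(\theta^{-n}e^{(h-s)R}),\]
and the number we are counting lies between $\langle I_{R-2\theta}\phi,\psi\rangle$ and $\langle I_{R+2\theta}\phi,\psi\rangle$. Taking $\theta=ce^{-sR/(n+1)}$ gives the estimate. It shows that every coset contains an element with $|\gamma|\leq C\log q$, which bounds the diameter.
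\end{proof}

\subsection{Walls and chambers}
We call the hyperplanes $\gamma P$, $\gamma\in\Gamma$, \emph{walls}, and the components of their complement \emph{chambers}. Chambers and walls are the vertices and edges of a tree $\TT$, which we root at the chamber $D_0$ containing $o$. We choose $o$ so that $P$ is a wall of $D_0$. Let $P^-$ and $P^+$ be the half-spaces bounded by $P$, with $o\in P^-$. Orienting the edge $\gamma P$ from $\gamma P^-$ to $\gamma P^+$ gives a $\Gamma$-invariant orientation of $\TT$.

\begin{lem}\label{lem_walls} The following hold.
\begin{itemize}
\item[(a)] If $Z$ is a half-space and $O\subset\overline{\HH}{}^n$ is an open set that meets the sphere at infinity, then some element of $\Gamma$ maps the closure of $Z$ into $O$.
\item[(b)] Every chamber has infinitely many walls.
\item[(c)] At most $Ce^{ht}$ walls meet a ball of radius $t$. Moreover, there is a $\delta<h$ such that if the center of the ball lies in the closure of a chamber $D$, then at most $Ce^{\delta t}$ of them are walls of $D$.
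\item[(d)] Let $Z$ be a half-space not containing $o$, and let $z$ be its point closest to $o$. Then
\[\dist(o,y)\geq\dist(o,z)+\dist(z,y)-\log 4\quad\text{for all }y\in Z.\]
The number of $\gamma\in\Gamma$ with $|\gamma|\leq R$ for which $Z$ contains $\gamma o$ or $\gamma P$ is at most $Ce^{h(R-\dist(o,Z))}$.
\end{itemize}
\end{lem}

\begin{proof} (a) Pairs of fixed points of elements of $\Gamma$ are dense among pairs of points at infinity. Take a high power of an element whose attracting fixed point is in $O$ and whose repelling fixed point is outside the closure of $Z$.

(b) By (a), every half-space contains a wall, so a chamber $D$ has two distinct walls $E$ and $E'$. They are a positive distance apart, as $\Sigma$ is compact and embedded. An element preserving both fixes their common perpendicular and is trivial. So the orbit of $E'$ under the stabilizer of $E$ is an infinite set of walls of $D$.

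(c) Since $\Pi$ acts cocompactly on $P$, a wall meeting the ball can be written as $\gamma P$ with $\gamma o$ within $t+C$ of its center. This gives the first claim. There are at most two orbits of chambers. The stabilizer of $D$ acts cocompactly on the convex set $\overline D\neq\HH^n$, so it is convex cocompact and not a lattice. The critical exponent of such a group is strictly less than $h$ \cite{Sul,Tuk}. As it has at most two orbits of walls of $D$, the same argument gives the second claim.

(d) The angle at $z$ between $o$ and $y$ is at least $\pi/2$, so $\cosh\dist(o,y)\geq\cosh\dist(o,z)\cosh\dist(z,y)$. This implies the inequality. For the elements being counted, it shows that $\gamma o$ is within $R-\dist(o,Z)+C$ of $z$.
\end{proof}

Congruence covers were used to separate walls and produce free quotients by Millson \cite{Mil} and Lubotzky \cite{Lub}. We need a quantitative version.

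\begin{lem}\label{lem_separate} There is a $C>0$ such that if $q\geq Ce^L$, then distinct walls meeting a common ball of radius $L$ lie in distinct $\Gamma_q$-orbits.
\end{lem}

\begin{proof} As $\Gamma_q$ is normal, we may assume that the center of the ball is at bounded distance from $o$. If $\gamma P$ meets the ball, then the coordinates of $\gamma w\in\OO^{n+1}$ are $O(e^L)$. Their other Galois conjugates are $O(1)$, because $f(\gamma w)=f(w)$ and the conjugate forms are definite. Suppose $\gamma'\in\Gamma_q$ and $\gamma'\gamma P$ also meets the ball. Then $\gamma'\gamma w-\gamma w\in q\OO^{n+1}$. A non-zero element of $q\OO$ has a conjugate of absolute value at least $q$, so $\gamma'\gamma w=\gamma w$.
\end{proof}

\subsection{Non-commensurable pieces}
Let $n\geq 3$. For a positive integer $a$, consider the form
\[f_a=-\sqrt2x_0^2+x_1^2+\dots+x_{n-1}^2+ax_n^2\]
over $\QQ(\sqrt2)$. We use two facts from \cite[Section 4.2 and Lemma 3.5]{GelLev}, both of which build on work of Gromov and Piatetski-Shapiro \cite{GroPia}.

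\begin{prp}\label{prp_hybrid} Let $n\geq 3$.
\begin{itemize}
\item[(a)] There are $a$ and $a'$ such that $\Gamma^{f_a}\backslash\HH^n$ and $\Gamma^{f_{a'}}\backslash\HH^n$ are not commensurable.
\item[(b)] Let $W$ and $W'$ be compact $n$-manifolds with totally geodesic boundary, cut out of two non-commensurable arithmetic manifolds. If a finite cover of $W$ and a finite cover of $W'$ are embedded in the same complete hyperbolic $n$-manifold, then their interiors are disjoint.
\end{itemize}
\end{prp}

\subsection{Retractions and torsion}
The next result is due to Bergeron, Haglund and Wise \cite{BHW}, building on \cite{HagWis}.

\begin{thm}\label{thm_retract} The group $\Gamma^f$ has a finite index subgroup $\Gamma_0$ such that every convex cocompact subgroup $J<\Gamma_0$ is separable in $\Gamma_0$ and is a retract of a finite index subgroup of $\Gamma_0$.
\end{thm}

By Scott's criterion \cite{Sco}, separability means that every compact subset of $J\backslash\HH^n$ embeds in $\Gamma\backslash\HH^n$ for some finite index subgroup $\Gamma<\Gamma_0$ containing $J$.

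Our source of torsion is the family of immersed $2$-complexes $X_p$ constructed by Sun \cite{Sun} (see Section 1.2 of that paper). Their fundamental groups give the following.

\begin{thm}\label{thm_sun} For every $p\geq 2$, the fundamental group of any closed hyperbolic $3$-manifold has a convex cocompact subgroup $J$ of infinite index with $H_1(J)_{\tors}\cong\ZZ/p\ZZ$.
\end{thm}

\section{Covers of small diameter}\label{sec_covers}

\subsection{The random cover}
Fix a base pair $(\Gamma,w)$. The finite oriented graph $G=\Gamma_q\backslash\TT$ is dual to the preimage $\widehat\Sigma$ of $\Sigma$ in $M_q$. It has at most $m$ edges, and may have loops and multiple edges.

\begin{dff} Let $\sigma=(\sigma_\alpha)$ be a family of permutations of $\{1,\dots,N\}$, indexed by the edges $\alpha$ of $G$. Cut $M_q$ along $\widehat\Sigma$ and take $N$ copies of the result. For all $\alpha$ and $i$, glue the negative side of the hypersurface $\alpha$ in copy $i$ to its positive side in copy $\sigma_\alpha(i)$. We denote the resulting, possibly disconnected, cover of $M_q$ by $M_\sigma$, and its dual graph by $G_\sigma$.
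\end{dff}

Over each edge $\alpha$ of $G$, the graph $G_\sigma$ has $N$ initial half-edges, which we call \emph{tails}, and $N$ terminal half-edges, which we call \emph{heads}. The permutation $\sigma_\alpha$ matches the tails to the heads. We will choose the $\sigma_\alpha$ independently and uniformly.

Set $A=1+2/(h-\delta)$, with $\delta$ as in Lemma \ref{lem_walls}. Given a large number $R$, we take a prime $q$ and an integer $N$ with
\begin{equation}\label{eq_param}
R^A\leq q\leq 2R^A,\qquad N=\left\lfloor\frac{\varepsilon e^{2hR}}{mR}\right\rfloor,
\end{equation}
where $\varepsilon>0$ is a small constant. As $R\to\infty$ we have, uniformly in $q$,
\begin{equation}\label{eq_sizes}
m\leq R^C=N^{o(1)}\quad\text{and}\quad e^{hR}=N^{1/2+o(1)}.
\end{equation}

\begin{prp}\label{prp_random} There are $\varepsilon,C>0$ such that the following holds with probability tending to $1$ as $R\to\infty$, uniformly in $q$. For every edge $\beta$ of $G_\sigma$, the manifold obtained by cutting $M_\sigma$ along the hypersurface $\beta$ is connected and has diameter at most $2R+C$ in its path metric. In particular, the same is true of $M_\sigma$.
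\end{prp}

\subsection{Two large trees}
For a wall $E$, let $Z_E$ be the half-space bounded by $E$ that does not contain $o$. Let $z_E$ be the point of $E$ closest to $o$, and put $\rho(E)=\dist(o,z_E)$. Fix distinct walls $E_1,\dots,E_{40}$ of $D_0$.

\begin{lem}\label{lem_trees} There are $a_1,\dots,a_{40},b_+,b_-\in\Gamma$ and $c>0$ such that, for $R$ large and $q$ as in \eqref{eq_param}, some set $U\subset\{\gamma\in\Gamma:|\gamma|\leq R\}$ has the following properties for each choice of sign.
\begin{itemize}
\item[(a)] At least $3m/4$ cosets of $\Gamma_q$ contain at least $ce^{hR}/m$ elements of $U$ each.
\item[(b)] The half-spaces $a_j\gamma b_\pm P^\pm$, for $1\leq j\leq 40$ and $\gamma\in U$, are pairwise disjoint, and $a_j\gamma b_\pm P^\pm$ lies in the interior of $Z_{E_j}$.
\item[(c)] Let $\TT^\pm$ be the smallest subtree of $\TT$ containing the root and all the edges $a_j\gamma b_\pm P$. Distinct edges of $\TT^\pm$ that share a vertex have distinct images in $G$.
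\end{itemize}
\end{lem}

\begin{proof} Let $S=\{\gamma\in\Gamma:R-1<|\gamma|\leq R\}$. By Lemma \ref{lem_cosets} and \eqref{eq_sizes}, we have $\card S\geq ce^{hR}$ and every coset contains $(1+o(1))\card S/m$ elements of $S$. If $U\subset S$ and $\card U\geq 0.9\card S$, then at most $(0.2+o(1))m$ cosets lose more than half of these elements, so (a) holds. It therefore suffices to obtain (b) and (c) by removing at most a tenth of $S$.

We start with (b). Choose a point $\xi$ at infinity with trivial stabilizer in $\Gamma$. Let $Z(t)$ be the half-space not containing $o$ whose boundary is orthogonal to the ray $[o,\xi)$ at distance $t$ from $o$. By Lemma \ref{lem_walls}(d), there is a $t_0$ independent of $R$ such that
\[U_0=\{\gamma\in S:\ \gamma o\notin Z(t_0)\text{ and }\gamma^{-1}o\notin Z(t_0)\}\]
has at least $0.95\card S$ elements. The sets $Z(t_0+1)$ and $\HH^n\setminus Z(t_0)$ have disjoint closures in $\overline{\HH}{}^n$, so every geodesic segment from one to the other passes within some distance $C_0$ of $o$. Since $Z(t)$ shrinks to $\xi$, we can fix $t\geq t_0+1$ so that $Z=Z(t)$ is disjoint from $gZ$ for all $g\in\Gamma\setminus\{1\}$ with $|g|\leq 4C_0+1$.

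We claim that $Z$ and the half-spaces $\gamma Z$, $\gamma\in U_0$, are pairwise disjoint. Let $\gamma\in U_0$ and $y\in\gamma Z$. As $\gamma^{-1}o\notin Z(t_0)$, the segment $[o,y]$ passes within $C_0$ of $\gamma o$. If also $y\in\gamma'Z$ with $\gamma'\in U_0$, then it passes within $C_0$ of $\gamma'o$ as well. Because $|\gamma|$ and $|\gamma'|$ differ by at most $1$, we get $|\gamma^{-1}\gamma'|\leq 4C_0+1$, and hence $\gamma=\gamma'$. If instead $y\in Z$, then $[\gamma o,y]$ passes within $C_0$ of $o$. We then have both
\[\dist(o,y)\geq|\gamma|+\dist(\gamma o,y)-2C_0\quad\text{and}\quad\dist(\gamma o,y)\geq|\gamma|+\dist(o,y)-2C_0.\]
So $|\gamma|\leq 2C_0$, which is false for large $R$. This proves the claim.

By Lemma \ref{lem_walls}(a), we can choose $b_\pm$ with $b_\pm P^\pm\subset Z$, and $a_j$ mapping $\HH^n\setminus Z$ into the interior of $Z_{E_j}$. These elements do not depend on $R$, and (b) holds for every $U\subset U_0$.

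We turn to (c). The \emph{parent} $E'$ of a wall $E$ is the edge preceding it on the path from the root. The walls of $D_0$ are given a common formal parent $E'$, with $z_{E'}=o$ and $\rho(E')=0$. Put $L=2\log(R)/(h-\delta)$, and call $E$ \emph{long} if $\dist(z_{E'},z_E)>L$. Lemma \ref{lem_walls}(d) gives
\[\rho(E)\geq\rho(E')+\dist(z_{E'},z_E)-\log 4.\]
By Lemma \ref{lem_walls}(c), at most $Ce^{\delta s}$ children $E$ of $E'$ satisfy $\dist(z_{E'},z_E)\leq s$. Hence
\[\sum_{E\text{ a long child of }E'}e^{-h\rho(E)}\leq Ce^{-(h-\delta)L}e^{-h\rho(E')}=CR^{-2}e^{-h\rho(E')}.\]
Choose $C_1$ so that $|u|$ and $\rho(uP)$ are at most $R+C_1$ for all $u=a_j\gamma b_\pm$ with $\gamma\in S$. The first part of Lemma \ref{lem_walls}(c) shows that the sum of $e^{-h\rho(E')}$ over all $E'$ with $\rho(E')\leq R+C_1$ is at most $CR$. Therefore
\[\sum_{E\text{ long},\ \rho(E)\leq R+C_1}e^{-h\rho(E)}\leq C/R.\]
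By Lemma \ref{lem_walls}(d), there are thus at most $Ce^{hR}/R=o(\card S)$ elements $\gamma\in U_0$ such that one of the walls $a_j\gamma b_\pm P$ lies in $Z_E$ for a long wall $E$. Let $U$ be obtained by removing them from $U_0$.

The trees $\TT^\pm$ now contain no long edges. So all the edges of $\TT^\pm$ at a given vertex meet the ball of radius $L$ around $z_{E'}$, where $E'$ is the (possibly formal) edge leading into that vertex. Since $q\geq R^A=Re^L$, Lemma \ref{lem_separate} gives (c).
\end{proof}

\subsection{Exploring the cover}

\begin{proof}[Proof of Proposition \ref{prp_random}]
Call the $mN$ points of $M_\sigma$ that lie over the image of $o$ in $M$ \emph{marked}. They are labeled by pairs $(\Gamma_qg,i)$ with $g\in\Gamma$ and $1\leq i\leq N$. We label an edge of $G_\sigma$ by its tail. Fix the labels of two marked points $x_\pm=(\Gamma_qg_\pm,i_\pm)$ and of an edge $\beta$. We will show that
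\begin{equation}\label{eq_goal}
\PP\left[\begin{array}{c}\text{$x_+$ and $x_-$ are joined by a path of length $\leq 2R+C$}\\ \text{that avoids the hypersurface $\beta$}\end{array}\right]\geq 1-N^{-4}.
\end{equation}

This suffices. Indeed, there are at most $(mN)^3=o(N^4)$ choices of labels, so we only need that every point of $M_\sigma\setminus\beta$ is joined to a marked point by a path of bounded length avoiding $\beta$. We may assume that the point lifts to a chamber $D$. Recall that the stabilizer of $D$ acts cocompactly on $\overline D$. If $D$ is a translate of $D_0$, then there is a point of $\Gamma o$ at bounded distance within $D$. Otherwise, all chambers adjacent to $D$ are translates of $D_0$, and two walls of $D$ are at bounded distance. By Lemma \ref{lem_separate}, at most one of these projects to $\beta$, and we cross the other.

\medskip
\noindent\emph{Step 1: the forest.} Let $\pi_\pm:\HH^n\to M_\sigma$ be the lift of the map $y\mapsto\Gamma_qg_\pm y$ that sends $o$ to $x_\pm$. It induces a map of graphs $\TT\to G_\sigma$, whose composition with the projection to $G$ does not depend on $\sigma$. As $\Gamma_q$ is normal, Lemma \ref{lem_trees}(c) also holds for this composition.

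The tree $\TT^\pm$ has $40$ \emph{branches}, starting with the edges $E_1,\dots,E_{40}$. Keep $20$ branches of $\TT^+$. We can then keep $20$ branches of $\TT^-$ in such a way that the $40$ initial edges of the branches kept lie over distinct edges of $G$. Let $\mathcal F$ be the disjoint union of the two rooted trees that remain, mapped to $G_\sigma$ by $\pi_+$ and $\pi_-$.

By Lemma \ref{lem_trees}(b), the terminal edges of the $j$th branch of $\TT^\pm$ are the distinct walls $uP$ with $u=a_j\gamma b_\pm$ and $\gamma\in U$, and $Z_{uP}=uP^\pm$. We call these edges \emph{leaves} and the other edges \emph{inner}. The \emph{type} of the leaf $uP$ is the coset $\Gamma_qg_\pm u$. It determines the edge of $G$ below the leaf.

Every edge of $\mathcal F$ has a \emph{near} endpoint, the one closer to the root. The image in $G_\sigma$ of its half at that endpoint will be called \emph{its half-edge}. The half-edge of a leaf of $\TT^+$ is a tail, and that of a leaf of $\TT^-$ is a head.

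Suppose that $\sigma$ matches the half-edges of leaves $u_+P$ of $\TT^+$ and $u_-P$ of $\TT^-$ that have the same type. Then $\pi_+(u_+D_0)$ and $\pi_-(u_-D_0)$ are the same vertex of $G_\sigma$. The corresponding open piece of $M_\sigma$ maps injectively to $M_q$, where the points $\pi_\pm(u_\pm o)$ have the same image. So these two points coincide, and
\begin{equation}\label{eq_path}
\pi_+([o,u_+o])\cup\pi_-([o,u_-o])
\end{equation}
is a path of length at most $2R+C$ from $x_+$ to $x_-$. The only hypersurfaces it can cross are the images of the two leaves and of their ancestors.

\medskip
\noindent\emph{Step 2: the exploration.} We reveal $\sigma$ one edge at a time, starting with $\beta$. A vertex of $G_\sigma$ is \emph{seen} if it is the image of one of the roots or an endpoint of a revealed edge. After $\beta$, each step reveals the partner of an unmatched half-edge at a seen vertex. The step is a \emph{collision} if this partner lies at a vertex that was already seen. The partner is uniformly distributed among the unmatched half-edges of the opposite kind over the same edge of $G$, and these lie at distinct vertices. So, conditionally on the past, step $t$ is a collision with probability at most
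\begin{equation}\label{eq_collision}
(t+3)/(N-t).
\end{equation}

Declare the two roots \emph{reached}, and go through the inner edges of $\mathcal F$ by increasing value of $\rho$, so that parents come before their children. An edge whose near endpoint has not been reached is skipped. Otherwise:
\begin{itemize}
\item[-] If its half-edge is already matched, the edge is \emph{blocked}.
\item[-] If not, we reveal the partner of its half-edge. In case of a collision the edge is again \emph{blocked}. Otherwise its far endpoint is declared reached.
\end{itemize}
At the end, a leaf whose near endpoint has been reached is called \emph{free} if its half-edge is unmatched, and \emph{blocked} otherwise.

Distinct reached vertices have distinct images, except possibly for the two roots. By Lemma \ref{lem_trees}(c) and the choice of branches, the edges of $\mathcal F$ with reached near endpoint therefore have distinct half-edges. For the same reason, none of these half-edges is the partner revealed in a step without collision. So the half-edge of a blocked edge belongs to $\beta$ or to an edge revealed in a collision. Thus, at any time,
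\begin{equation}\label{eq_blocked}
\#\{\text{blocked edges}\}\leq 2+2\cdot\#\{\text{collisions}\}.
\end{equation}

In Step 4 the process will be continued by revealing the partners of some free leaves. The following bounds include those steps.

\medskip
\noindent\emph{Step 3: many leaves are free.} Call an inner edge \emph{early} if $\rho\leq R/2$. By Lemma \ref{lem_walls}(c) and \eqref{eq_sizes}, there are at most $N^{1/4+o(1)}$ early edges. By \eqref{eq_collision}, the probability that they cause at least $9$ collisions is at most
\[\left(N^{1/4+o(1)}\cdot N^{-3/4+o(1)}\right)^9=N^{-9/2+o(1)}.\]
The whole forest has at most $N^{1/2+o(1)}$ edges. So, with $l=\lceil N^{1/8}\rceil$, the probability of at least $l$ collisions in total is at most
\[\left(N^{1/2+o(1)}\cdot N^{-1/2+o(1)}\right)^l\big/\,l!\leq 2^{-l}.\]

Suppose that neither event has occurred by the end of Step 2. By \eqref{eq_blocked}, at most $18$ early edges are blocked. We can thus select in each of the two trees a branch with no blocked early edge. A leaf of a selected branch that is not free is either blocked or lies beyond a blocked edge $E$ with $\rho(E)>R/2$. By Lemma \ref{lem_walls}(d), at most $Ce^{hR/2}=N^{1/4+o(1)}$ leaves lie beyond such an edge. So all but $N^{3/8+o(1)}$ leaves of the selected branches are free.

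On the other hand, $e^{hR}/m=N^{1/2+o(1)}$, and the map $\Gamma_q\gamma\mapsto\Gamma_qg_\pm a_j\gamma b_\pm$ permutes the cosets. With $c$ as in Lemma \ref{lem_trees}(a), each selected branch therefore has at least
\[\nu=\lfloor ce^{hR}/(2m)\rfloor\]
free leaves of each of at least $3m/4$ types. Hence there are at least $m/2$ types for which both $\TT^+$ and $\TT^-$ have at least $\nu$ free leaves.

\medskip
\noindent\emph{Step 4: joining the trees.} For each of these types, pick $\nu$ free leaves of $\TT^+$, and reveal the partners of their half-edges one at a time. These half-edges are distinct tails, so each is still unmatched when its turn comes. A step is a \emph{success} if the partner is the half-edge of a free leaf of $\TT^-$ of the same type.

The half-edges of free leaves of $\TT^-$ lie at seen vertices, so they can only be used up by collisions. As long as there have been fewer than $l$ collisions, each step is thus a success with conditional probability at least $(\nu-l)/N\geq\nu/(2N)$. The probability of ending with no success and fewer than $l$ collisions is therefore at most
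\[\left(1-\frac{\nu}{2N}\right)^{m\nu/2}\leq\exp\left(-\frac{m\nu^2}{4N}\right)\leq\exp\left(-\frac{c^2R}{20\,\varepsilon}\right).\]
Since $\log N\leq 2hR$, this is at most $N^{-5}$ if $\varepsilon$ is small enough.

After a success, the path \eqref{eq_path} only crosses edges that were revealed after $\beta$, so it avoids $\beta$. Adding up the three error probabilities proves \eqref{eq_goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_cover}]
After passing to a finite cover, we may assume that $M$ comes from a base pair. Let $C$ be as in Proposition \ref{prp_random} and put $R=(d-C)/2$. A prime $q$ as in \eqref{eq_param} exists by Bertrand's postulate. We obtain a cover $M_\sigma$ of diameter at most $d$ and of volume $mN\vol(M)\geq ce^{hd}/d$.
\end{proof}

\section{Counting}

\subsection{The upper bound}
In dimension $3$ we use the following model, which will also serve to bound torsion. The estimate on tube radii in its proof is classical (compare \cite{Rez,You}).

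\begin{lem}\label{lem_model} There is a universal $C>0$ with the following property. A closed hyperbolic $3$-manifold $M$ of volume $v$ and diameter at most $d$ is homotopy equivalent to a simplicial complex $X$ with the mapping cylinders of maps $X_j\to S^1$ attached, where
\begin{itemize}
\item[-] $X$ has at most $Cv$ vertices, all of degree at most $C$,
\item[-] the $X_j$ are disjoint non-empty subcomplexes of $X$, and
\item[-] the $j$th map is given by an integral simplicial $1$-cocycle on $X_j$ bounded in absolute value by $Ce^{2r_j}$, where $0\leq r_j\leq d$ and $\sum_jr_j\leq Ce^{2d}$.
\end{itemize}
\end{lem}

\begin{proof} Let $\mu\leq 1$ be a Margulis constant for $\HH^3$. The points of $M$ lying on an essential loop of length less than $\mu/2$ form disjoint open tubes $V_j$. Let $r_j$ be the radius of $V_j$ and $\ell_j$ the length of its core. Cover the complement of the tubes, the thick part, by the open balls of radius $\mu/20$ around a maximal $\mu/20$-separated subset of it. Let $Y$ be the union of these balls and $X$ their nerve. The concentric balls of half the radius are disjoint and embedded, which bounds the number of vertices of $X$ and their degrees.

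If a lift of one of our balls meets a lift of a tube, then it lies in the corresponding component of the lifted $\mu$-thin part. So it meets no other lifted tube. Lifted tubes are convex, so all non-empty intersections of balls, with or without a tube, are contractible. Let $X_j\subset X$ be the nerve of the induced cover of $Y\cap V_j$. These subcomplexes are disjoint and non-empty. By the nerve lemma \cite[Section 4G]{Hat}, a partition of unity defines a homotopy equivalence $Y\to X$ that restricts to homotopy equivalences $Y\cap V_j\to X_j$. Since $M=Y\cup\bigcup_jV_j$ and $V_j$ deformation retracts to its core, $M$ has a homotopy type of the required form.

The nearest point projection from $V_j$ to its core $\RR/\ell_j\ZZ$ is $1$-Lipschitz. On the intersection of $V_j$ with a ball, it lifts to a real function of absolute value at most $1$. The differences of these functions, divided by $\ell_j$, form an integral cocycle that represents the map $X_j\to S^1$ and is bounded by $2/\ell_j$. By Dirichlet's approximation theorem, some non-trivial power of the core has translation length at most $\sqrt{\ell_j}$ and rotation angle at most $2\pi\sqrt{\ell_j}$. It moves points at distance $r_j$ from its axis by at most $8\sqrt{\ell_j}\,e^{r_j}$. This must be at least $\mu/2$, so $1/\ell_j\leq Ce^{2r_j}$.

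Finally, fix a point $x$ in the thick part. A shortest path from $x$ to the core of $V_j$ meets $\partial V_j$ within distance $d-r_j$ of $x$, at a point of one of our balls. In particular $r_j\leq d$. Different tubes give different balls, so comparing volumes yields $\#\{j:r_j\geq t\}\leq Ce^{2(d-t)}$. Summing over the integers $t\geq 0$ gives $\sum_jr_j\leq Ce^{2d}$.
\end{proof}

\begin{prp}\label{prp_upper} Let $n\geq 3$. For large $v$ and $d$, there are at most $\exp(Cvd)$ closed hyperbolic $n$-manifolds of volume at most $v$ and diameter at most $d$.
\end{prp}

\begin{proof} By \eqref{eq_vol} we may assume that $\log v\leq Cd$. For $n\geq 4$, the claim then follows from the bound $\exp(Cv\log v)$ of \cite{BGLM}. For $n=3$, Mostow rigidity reduces us to counting the data in Lemma \ref{lem_model}. There are at most $\exp(Cv\log v)$ choices for $X$ and the $X_j$, and at most $(Ce^{2d})^{Cv}$ choices for the cocycles.
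\end{proof}

\subsection{The lower bound}
Gelander and Levit \cite{GelLev} distinguish commensurability classes by marking a single vertex of a graph with a piece of a different arithmetic manifold. We do the same with a single edge. Since we cannot afford to insert such pieces anywhere else, we need an additional argument to control how many of our manifolds lie in one class.

\begin{thmrep}{\ref{thm_count}} For every $n\geq 3$ there is a $C>0$ such that, for all large $d$,
\[(n-1)d-C\log d\leq \log\log NC^{\diam}_n(d)\leq\log\log N^{\diam}_n(d)\leq (n-1)d+\log d+C.\]
\end{thmrep}

\begin{proof} The upper bound follows from Proposition \ref{prp_upper} and \eqref{eq_vol}.

For the lower bound, take $a$ and $a'$ as in Proposition \ref{prp_hybrid}(a). Consider the base pairs $(\Gamma,\mathbf e_n)$ and $(\Gamma',\mathbf e_n)$, where $\Gamma=\Gamma^{f_a}$ and $\Gamma'=\Gamma^{f_{a'}}$. We apply Section \ref{sec_covers} to the first of them, with $R$ large. The two forms agree on $\mathbf e_n^\perp$, so $\mathbf e_n$ has the same stabilizer $\Pi_q$ in $\Gamma_q$ and in $\Gamma'_q$. Thus $M_q$ and $M'_q=\Gamma'_q\backslash\HH^n$ both contain the hypersurface $\Sigma_q=\Pi_q\backslash P$, whose volume is at most $Cm$.

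\medskip
\noindent\emph{The manifolds.} At least half of the $(N!)^{\card{E(G)}}$ families $\sigma$ satisfy the conclusion of Proposition \ref{prp_random}. With the marked point $(\Gamma_q,1)$ as base point, each of these determines a subgroup $\Delta<\Gamma_q$ with $M_\sigma=\Delta\backslash\HH^n$. This subgroup contains $\Pi_q$. Two families that give the same subgroup differ by a relabeling of the fibers over the vertices of $G$, and there are $(N!)^{\card{V(G)}}$ relabelings. By Lemmas \ref{lem_walls}(b) and \ref{lem_separate}, all vertices of $G$ have degree at least $3$, so $\card{E(G)}>\card{V(G)}$. We thus obtain at least $N!/2$ distinct subgroups $\Delta$.

Let $W_\Delta$ be $\Delta\backslash\HH^n$ cut along the image of $P$, and let $W'$ be $M'_q$ cut along $\Sigma_q$. Both are bounded by a positive and a negative copy of $\Sigma_q$. Gluing the positive copy of each to the negative copy of the other gives a closed hyperbolic manifold $Y_\Delta$. Every point of $W'$ is within $\diam(M'_q)$ of $\partial W'$. So Proposition \ref{prp_random} and Lemma \ref{lem_cosets} give
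\begin{equation}\label{eq_diamY}
\diam(Y_\Delta)\leq 2R+C\log R.
\end{equation}

Let $\Omega_\Delta$ be the closure of the component of $\HH^n\setminus\Delta P$ that contains $o$. It is the universal cover of $W_\Delta$. We note that this subset of $\HH^n$ determines $\Delta$. Indeed, the set
\[\{\gamma\in\Gamma_q:\ \gamma P\subset\partial\Omega_\Delta\}\]
is contained in $\Delta\Pi_q=\Delta$. Since $W_\Delta$ is connected, $\Delta$ is an HNN extension of $\pi_1(W_\Delta)$. The set above contains $\pi_1(W_\Delta)$ and a stable letter, so it generates $\Delta$.

\medskip
\noindent\emph{The size of a class.} Fix one of our subgroups $\Delta_0$ and put $\Omega=\Omega_{\Delta_0}$. We claim that $Y_\Delta$ is commensurable with $Y_{\Delta_0}$ for at most $\exp(Cm^3)$ of the subgroups $\Delta$.

First, the stabilizer $\Lambda$ of $\Omega$ in $\Isom(\HH^n)$ is discrete. To see this, consider the span of the unit normals of the boundary hyperplanes of $\Omega$. It is $\Pi_q$-invariant and strictly contains $\RR\mathbf e_n$. As $\Pi_q$ acts irreducibly on $\mathbf e_n^\perp$, the span is $\RR^{n+1}$. The boundary hyperplanes are locally finite, so an element of $\Lambda$ close to the identity fixes a spanning set of normals and is trivial.

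Let $P_1$ and $P_2$ be boundary hyperplanes of $\Omega$ over the two boundary components of $W_{\Delta_0}$, and let $\Lambda_j$ be the stabilizer of $P_j$ in $\Lambda$. It preserves the sides of $P_j$, so it acts faithfully on $P_j$, as a lattice.

Now suppose that $Y_\Delta$ and $Y_{\Delta_0}$ have a common finite cover. By Proposition \ref{prp_hybrid}(b), applied to connected components, the preimages of $W_\Delta$ and $W_{\Delta_0}$ in this cover coincide. So there is a $g\in\Isom(\HH^n)$ with $g\Omega_\Delta=\Omega$. Composing with an element of $\Lambda$, we may assume that $gP=P_j$ for some $j\in\{1,2\}$. Then $g\Pi_qg^{-1}<\Lambda_j$.

Covolumes of lattices in $\Isom(\HH^{n-1})$ are bounded away from zero \cite{KazMar}, so this subgroup has index at most $Cm$. The group $\Pi_q$ has index at most $m$ in $\Pi$, so it can be generated by $Cm$ elements, and the same then holds for $\Lambda_j$. A group with $r$ generators has at most $s(s!)^r$ subgroups of index at most $s$. Hence there are at most $\exp(Cm^3)$ possibilities for the pair $(j,g\Pi_qg^{-1})$.

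If $(\Delta,g)$ and $(\Delta',g')$ give the same pair, then $g'^{-1}g$ preserves $P$ and its sides, normalizes $\Pi_q$ and maps $\Omega_\Delta$ to $\Omega_{\Delta'}$. The normalizer of $\Pi_q$ in $\Isom(P)$ is a lattice, so it contains $\Pi_q$ with index at most $Cm$. Because $\Pi_q$ preserves $\Omega_\Delta$, this leaves at most $Cm$ possibilities for $\Omega_{\Delta'}$, and hence for $\Delta'$. The claim follows.

\medskip
By \eqref{eq_sizes}, the manifolds $Y_\Delta$ represent at least
\[\tfrac12N!\exp(-Cm^3)\geq e^N\]
commensurability classes, and $\log N\geq 2hR-C\log R$. In view of \eqref{eq_diamY}, taking $2R=d-C\log d$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_vol}]
By Theorem \ref{thm_count}, there are at least $\exp(d^{-C_1}e^{hd})$ classes, for some $C_1>0$. By Proposition \ref{prp_upper}, at most $\exp(Cd^{-C_1-1}e^{hd})$ of them contain a manifold of diameter at most $d$ and volume at most $d^{-C_1-2}e^{hd}$.
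\end{proof}

\section{Torsion}

It remains to prove the following.

\begin{thmrep}{\ref{thm_torsion}} For every $n\geq 3$ there is a $C>0$ such that, for $1\leq i\leq n-2$ and all large $d$,
\[(n-1)d-C\log d\leq \log\log T_{n,i}(d)\leq (n-1)d+C.\]
\end{thmrep}

\subsection{The upper bound}
For $n\geq 4$, this is \eqref{eq_bgs} combined with \eqref{eq_vol}. For $n=3$ we use Hadamard's inequality, as in the lemma of Gabber on which \cite{BGS,Pet} rely.

\begin{proof}[Proof of the upper bound for $n=3$]
Give the space in Lemma \ref{lem_model} its natural cell structure. Its $1$-cells are the edges of $X$, one vertical edge for each vertex of each $X_j$, and one circle for each $j$. Consider the matrix of the cellular boundary map $\partial_2$, with rows indexed by these $1$-cells. The at most $Cv$ rows of the first two kinds have bounded Euclidean norm. The entries of the row of the $j$th circle are, up to sign, the values of the $j$th cocycle. So its norm is at most $Cn_je^{2r_j}$, where $n_j$ is the number of vertices of $X_j$.

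The group $H_1(M)_{\tors}$ is the torsion subgroup of the cokernel of $\partial_2$. Its order divides every non-zero minor of maximal size, so it is at most the product of the norms of the non-zero rows. Since $\sum_jn_j\leq Cv$ and $v\leq Ce^{2d}$, we obtain
\[\log\card{H_1(M)_{\tors}}\leq Cv+\sum_j(\log n_j+2r_j)\leq Ce^{2d}.\qedhere\]
\end{proof}

\subsection{The lower bound}
The plan is to choose the base pair so that $M$ has a torsion class that is supported away from $\Sigma$ and survives relative to $\Sigma$. Each of the $N$ sheets of $M_\sigma$ will then contribute an independent class. The use of free products and retractions follows Sun \cite{Sun}.

\begin{lem}\label{lem_seed} Let $n\geq 3$, let $p$ be a prime, and suppose that $i=1$ or $2\leq i\leq n-3$. There are a base pair for the form $f_1$ and a class $z\in H_i(M\setminus\Sigma)$ such that $pz=0$ and the image of $z$ in $H_i(M,\Sigma)$ is non-zero.
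\end{lem}

\begin{proof} Let $\Gamma_0<\Gamma^{f_1}$ be as in Theorem \ref{thm_retract}. We first find a convex cocompact subgroup $J<\Gamma_0$ of infinite index such that $H_i(J)$ has an element of order $p$. For $3\leq j\leq n$, the subgroup $\Gamma^{(j)}<\Gamma_0$ that fixes $\mathbf e_{j+1},\dots,\mathbf e_n$ is the fundamental group of a closed orientable hyperbolic $j$-manifold. Let $J_1<\Gamma^{(3)}$ be given by Theorem \ref{thm_sun}. If $i=1$, take $J=J_1$. Otherwise, let $J$ be the intersection of $\Gamma^{(i+2)}$ with a finite index subgroup of $\Gamma_0$ that retracts onto $J_1$. Then $J$ retracts onto $J_1$, so $H_1(J)$ has an element of order $p$. By Poincar\'e duality in dimension $i+2<n$, so does $H_i(J)$.

Represent this element by a cycle $z$ in $J\backslash\HH^n$. Let $K\subset J\backslash\HH^n$ be a compact set that carries $z$ and a chain with boundary $pz$. The domain of discontinuity of $J$ is non-empty. Near one of its points, we can find a small half-space $Z$ that misses the preimage of $K$ and whose closure in $\overline{\HH}{}^n$ is disjoint from its non-trivial $J$-translates. Let $Z^*$ be the opposite half-space.

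By Lemma \ref{lem_walls}(a), there is a $w\in\Gamma_0\cdot\mathbf e_n$ such that $P=w^\perp\cap\HH^n$ and $Z^*$ have disjoint closures in $\overline{\HH}{}^n$. The stabilizer of $w$ in $\Gamma_0$ is residually finite and acts properly discontinuously on $\overline{\HH}{}^n\setminus\overline P$. So it has a finite index subgroup $\Pi$ whose non-trivial elements all move the closure of $Z^*$ off itself.

By Klein's combination theorem, $J$ and $\Pi$ generate their free product $J*\Pi$. The manifold $(J*\Pi)\backslash\HH^n$ is obtained by removing the interior of $Z$ from $J\backslash\HH^n$, removing the interior of $Z^*$ from $\Pi\backslash\HH^n$, and gluing along $\partial Z$. Both pieces become compact when their boundaries at infinity are added, so $J*\Pi$ is convex cocompact. The first piece contains $K$ and the second contains $\Sigma=\Pi\backslash P$.

By Theorem \ref{thm_retract}, there is a finite index subgroup $\Gamma<\Gamma_0$ that retracts onto $J*\Pi$ and is such that the disjoint union of $K$ and $\Sigma$ embeds in $M=\Gamma\backslash\HH^n$. In particular, $\Pi$ is the stabilizer of $w$ in $\Gamma$. The cycle $z$ defines a class in $H_i(M\setminus\Sigma)$ with $pz=0$. The composition $\Gamma\to J*\Pi\to J$ induces a map $H_i(M)\to H_i(J)$ that vanishes on the image of $H_i(\Sigma)$, but not on $z$. So $z$ is non-zero in $H_i(M,\Sigma)$.
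\end{proof}

\begin{proof}[Proof of the lower bound]
Poincar\'e duality gives $T_{n,n-2}(d)=T_{n,1}(d)$, so we may assume that $i$ is as in Lemma \ref{lem_seed}. Fix a prime $p>2n+3$, and apply Section \ref{sec_covers} to the base pair provided by that lemma.

By the prime number theorem for arithmetic progressions, for large $R$ the prime $q$ in \eqref{eq_param} can be chosen to be a primitive root modulo $p$. The group $\Gamma/\Gamma_q$ embeds in $\GL_{2n+2}(\ZZ/q\ZZ)$, whose order is a power of $q$ times $\prod_{j=1}^{2n+2}(q^j-1)$. As $q$ has order $p-1>2n+2$ modulo $p$, the degree $m$ is prime to $p$.

Recall that $\widehat\Sigma$ is the preimage of $\Sigma$ in $M_q$. Let $z_q\in H_i(M_q\setminus\widehat\Sigma)$ be the transfer of $z$. Then $pz_q=0$. Moreover, $z_q$ is non-zero in $H_i(M_q,\widehat\Sigma)$, because it projects to $mz\neq 0$ in $H_i(M,\Sigma)$.

Now take any $\sigma$ that satisfies the conclusion of Proposition \ref{prp_random}, and let $\widehat\Sigma_\sigma$ be the preimage of $\Sigma$ in $M_\sigma$. Its complement consists of $N$ copies of $M_q\setminus\widehat\Sigma$, and excision gives
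\[H_i(M_\sigma,\widehat\Sigma_\sigma)\cong H_i(M_q,\widehat\Sigma)^N.\]
The $N$ copies of $z_q$ define classes in $H_i(M_\sigma)$ that are killed by $p$ and have non-zero images in distinct summands of this group. So they generate a subgroup isomorphic to $(\ZZ/p\ZZ)^N$. We conclude that
\[\diam(M_\sigma)\leq 2R+C\quad\text{and}\quad\log\log\card{H_i(M_\sigma)_{\tors}}\geq\log N\geq 2hR-C\log R.\]
Taking $2R=d-C$ completes the proof.
\end{proof}

\end{document}
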